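\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\wt}{\widetilde}
\newcommand{\D}{\mathcal D}

\title{Haken $3$-manifolds have circularly orderable fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed, orientable Haken $3$-manifold has a circularly orderable fundamental group. This extends a theorem of Boyer, Gordon and Hu on toroidal manifolds and answers one of their questions. It follows that every such manifold has a finite cyclic cover with left-orderable fundamental group, and that Haken integer homology spheres have left-orderable fundamental groups. More generally, we obtain a circular order from any essential lamination with orderable cataclysms, for instance any tight one, with no hypothesis on its guts.
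\end{abstract}

\maketitle

\section{Introduction}

A non-trivial group is \emph{left-orderable} ($LO$) if left multiplication preserves some total order on it, and \emph{circularly orderable} ($CO$) if left multiplication preserves some circular order on it. For countable groups, these conditions amount to having a faithful orientation-preserving action on the line and on the circle respectively. We apply the same labels to a $3$-manifold whose fundamental group has the property.

The $L$-space conjecture predicts that three conditions on a closed, orientable, irreducible $3$-manifold are equivalent: being $LO$, not being an $L$-space ($NLS$), and carrying a co-orientable taut foliation ($CTF$) \cite{BGW,Juh}. Circular orders enter through a theorem of Ba and Clay: such a manifold, if its fundamental group is infinite, is $CO$ if and only if one of its finite cyclic covers is $LO$ \cite[Theorem 1.1]{BaCl}.

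Irreducible manifolds with positive first Betti number are $LO$ \cite{BRW}, and Seifert fibred manifolds with infinite fundamental group are $CO$ \cite[Theorem 1.2]{BaCl}. Atoroidal manifolds with a co-orientable taut foliation or a pseudo-Anosov flow are $CO$, while the Weeks manifold is not \cite{CD}. Recently Boyer, Gordon and Hu proved that every closed, orientable, irreducible, toroidal $3$-manifold is $CO$ \cite[Theorem 1.1]{BGH2}. They asked whether the same holds for Haken hyperbolic rational homology spheres \cite[Question 1.7]{BGH2}, and observed that it does when both sides of an incompressible surface have torsion in their first homology.

We show that an incompressible surface of any genus suffices. As usual, a closed, orientable $3$-manifold is \emph{Haken} if it is irreducible and contains a closed, two-sided, incompressible surface of positive genus.

\begin{theorem}\label{thm:haken}
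Every closed, orientable Haken $3$-manifold is $CO$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $W$ be a closed, orientable, irreducible $3$-manifold.
\begin{enumerate}
\item If $W$ is Haken, then it has a finite cyclic cover which is $LO$.
\item If $W$ is a Haken integer homology sphere, then it is $LO$.
\item If $\pi_1(W)$ is infinite and $W$ is not $CO$, then $W$ is hyperbolic and non-Haken.
\end{enumerate}
\end{corollary}

Part (2) was known for toroidal homology spheres \cite{BGH1}. It is what the $L$-space conjecture predicts, given the conjecture of Ozsv\'ath and Szab\'o that an irreducible integer homology sphere with infinite fundamental group is $NLS$.

Boyer, Gordon and Hu also ask whether every hyperbolic rational homology sphere with an essential lamination $\Lambda$ is $CO$ \cite[Question 1.6]{BGH2}. Let $\wt\Lambda$ be the lift of $\Lambda$ to the universal cover. A \emph{cataclysm} is a set of two or more leaves of $\wt\Lambda$ which is the full limit of a monotone sequence of leaves. The lamination is \emph{tight} if there are no cataclysms, and it has \emph{orderable cataclysms} if each cataclysm has a linear order invariant under its stabiliser. Calegari and Dunfield constructed circle actions from such laminations when the manifold is atoroidal and the guts of $\Lambda$ are solid tori \cite[\S 3]{CD}. We remove both assumptions.

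\begin{theorem}\label{thm:lam}
A closed, orientable $3$-manifold containing an essential lamination with orderable cataclysms is $CO$. In particular, this holds if it contains a tight essential lamination.
\end{theorem}

Both theorems come from the following result on manifolds with boundary. Given a $3$-manifold $Y$ and a subsurface $V\subset\partial Y$, let $X(Y,V)$ be the set of components of the preimage of $V$ in the universal cover of $Y$.

\begin{theorem}\label{thm:cusps}
Let $Y$ be a connected, orientable, irreducible $3$-manifold, not necessarily compact, and let $V\subset \partial Y$ be a subsurface whose components are $\pi_1$-injective. Then $X(Y,V)$ has a $\pi_1(Y)$-invariant circular order.
\end{theorem}

\begin{remark}[The method and its sources]
When the boundary consists of tori, closely related structures are known. Circle actions with a peripheral fixed point are obtained from finite depth foliations in \cite[Theorem 1.5]{BGH1}, and circular orders on the cusps of taut ideal triangulations are studied in \cite{FSS}. A boundary component of higher genus is transverse to no foliation, so we build the order directly, by induction along a hierarchy.

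The hierarchy is a variant of Gabai's sutured hierarchy \cite{Gab}. Its surfaces are bounded by ideal arcs, in the spirit of Lackenby \cite{Lac}, and its complexity is modelled on Scharlemann's \cite{Sch}. We prove what we need about it. It ends in balls, where the order comes from a network flow. Orders are then glued along surface subgroups; compare the amalgamation theorems of \cite{BG,CG}. The passage from circular orders at the branch points of a tree to a circular order on the group follows \cite{CD}.
\end{remark}

Our results leave two problems open. First, we do not show that the covers in Corollary \ref{cor:main}(1) can be chosen to be $NLS$ or $CTF$. For toroidal manifolds, $NLS$ covers are constructed in \cite[Theorem 1.4]{BGH2}, as are $CTF$ covers under additional hypotheses.

Second, Theorem \ref{thm:lam} does not cover all essential laminations. A cataclysm is not orderable if, for example, some element permutes its leaves cyclically. What remains of \cite[Question 1.6]{BGH2} is the following.

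\begin{question}\label{qn}
Let $W$ be a non-Haken hyperbolic $3$-manifold which contains essential laminations, each having a non-orderable cataclysm. Is $W$ $CO$?
\end{question}

A positive answer would include cases of the implication $CTF\Rightarrow LO$. Indeed, if $H_1(W)\cong\mathbb Z/2$ and $W$ has a taut foliation which is not co-orientable, then the double cover of $W$ is $CTF$, and it is $LO$ exactly when $W$ is $CO$.

\subsection*{Organisation}
In \S\ref{sec:background} we collect facts about circular orders and prove an amalgamation result. The decompositions that make up the hierarchy are described in \S\ref{sec:patterns}, and in \S\ref{sec:construction} we use them to construct circular orders for handlebodies. The results stated above are proved in \S\ref{sec:proofs}.

\section{Background material}\label{sec:background}

\subsection{Circularly ordered sets}

\begin{definition}
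A \emph{circular order} on a set $X$ is a map $c\colon X^3\to\{0,\pm1\}$ which vanishes exactly on the triples with a repeated entry and satisfies
\[
c(x_1,x_2,x_3)-c(x_1,x_2,x_4)+c(x_1,x_3,x_4)-c(x_2,x_3,x_4)=0.
\]
A triple is \emph{positive} if $c$ takes the value $1$ on it. For $x\neq y$ we write $I(x,y)=\{z: c(x,z,y)=1\}$ and $\bar I(x,y)=I(x,y)\cup\{x,y\}$. A \emph{cut} of $X$ is a linear order on $X$ whose increasing triples are positive.
\end{definition}

Suppose that $\emptyset\ne A\subset X$. A cut of $X$ restricts to a cut of $A$. Each $y\in X\setminus A$ also determines a cut of $A$, in which $a<a'$ when $(y,a,a')$ is positive. Extending a given circular order from $A$ to $X$ is the same as assigning a cut of $A$ to each element of $X\setminus A$ and linearly ordering the elements assigned to each cut. We use this description repeatedly.

Recall that free groups are bi-orderable, and that the fundamental group of an orientable surface, compact or not, is trivial or $LO$ \cite{CR}.

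\begin{lemma}\label{lem:free}
Suppose that $G$ preserves a circular order on $X$ and that the stabiliser of some $x\in X$ is trivial or $LO$. Then the order extends to an invariant circular order on $X\sqcup F$ for every free $G$-set $F$. In particular, $G$ is $CO$ if it is non-trivial.
\end{lemma}

\begin{proof}
Identify each orbit in $F$ with $G$, and assign to $g$ the cut of $X$ with least element $gx$. The elements of one orbit assigned to a given cut form a coset of the stabiliser of $x$, and we order them using a left-order of that stabiliser. Elements of different orbits are compared using a fixed linear order on the set of orbits.
\end{proof}

\subsection{Groups acting on trees}

A finite tree with a circular order on the edges at each vertex embeds accordingly in the plane. A walk around it traverses each directed edge once, and we call the resulting circular order on the directed edges the \emph{contour order}. Contour orders are compatible with passing to subtrees. This gives the next lemma.

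\begin{lemma}\label{lem:planar}
Suppose that $G$ acts on a tree $T$ and that the edges at each vertex are circularly ordered, equivariantly. Then the set of directed edges of $T$ has a $G$-invariant circular order. \qed
\end{lemma}

We also need to glue circularly ordered sets which overlap. Let $G$ act on a set $X$, and on a tree $T$ without inversions. Suppose that each $x\in X$ is equivariantly assigned a non-empty subtree $T_x$. For a vertex $v$ and an edge $e=vw$, put $X_v=\{x: v\in T_x\}$ and $X_e=X_v\cap X_w$.

\begin{proposition}\label{prop:amalgam}
Suppose that every $X_e$ is non-empty, and that the sets $X_v$ carry an equivariant family of circular orders which agree on the sets $X_e$. Suppose also that
\begin{itemize}
\item[$(*)$] any subgroup of the stabiliser $G_v$ which preserves a cut of $X_v$ preserves a linear order on the set of edges at $v$.
\end{itemize}
Then $X$ has a $G$-invariant circular order extending the orders on all the $X_v$.
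\end{proposition}

\begin{proof}
Orient the edges of $T$ invariantly, and set $X_v^n=\{x: d(v,T_x)\le n\}$. We construct equivariant circular orders $c^n_v$ on $X^n_v$, each extending the previous one, so that $c^n_v$ and $c^n_w$ agree on $X_v^n\cap X_w^n$ whenever $v$ and $w$ are adjacent. The orders $c_v^0$ are given. Assume that the $c^n_v$ have been constructed.

Let $e$ be an edge from $v$ to $w$. Each element of $X^n_v\cup X^n_w$ outside $X^n_v\cap X^n_w$ determines a cut of this non-empty intersection. Within each cut, place the elements of $X^n_v$ before those of $X^n_w$, keeping their given orders. This defines a circular order $c^n_e$ on $X^n_v\cup X^n_w$ which extends both $c^n_v$ and $c^n_w$.

Now fix $v$. The stabiliser in $G_v$ of a cut $\theta$ of $X_v^n$ preserves a cut of $X_v$. By $(*)$ we can therefore choose linear orders $<_{v,\theta}$ on the edges at $v$, equivariantly in the pair $(v,\theta)$. An element $x\in X^{n+1}_v\setminus X^n_v$ lies in $X^n_w$ for exactly one neighbour $w$ of $v$. If $e$ is the edge to $w$, then $x$ determines a cut of $X^n_v$ by means of $c^n_e$. Order the elements which determine a given cut $\theta$ first by their edges, using $<_{v,\theta}$, and then by $c^n_e$. This defines $c^{n+1}_v$, and it extends $c^n_e$ for every edge $e$ at $v$.

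Adjacent vertices are equidistant from a subtree only if both belong to it. Hence $X^{n+1}_v\cap X^{n+1}_w=X^n_v\cup X^n_w$, and on this set both $c^{n+1}_v$ and $c^{n+1}_w$ equal $c^n_e$. This completes the induction. The union $\bigcup_n c^n_v$ is a circular order on $X$ which does not depend on $v$, so it is $G$-invariant.
\end{proof}

\subsection{Polygons}

A \emph{bigon} or \emph{triangle} is a disc whose boundary consists of two or three arcs called \emph{edges}, alternating with arcs called \emph{corners}. A \emph{polygon} is a simply connected oriented surface, possibly non-compact, obtained by gluing bigons and triangles, its \emph{faces}, along edges. Its dual graph is a tree. Its \emph{ideal vertices} are the components of the union of the corners. The oriented boundary of a finite subpolygon circularly orders its ideal vertices, and these orders fit together to give the \emph{boundary order} on all the ideal vertices.

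\begin{lemma}\label{lem:polygon}
Let $f$ be a map from the ideal vertices of a polygon $P$ to a circularly ordered set. Suppose that $f$ separates the ends of each edge and takes the ideal vertices of each triangle, in boundary order, to a positive triple. Then $f$ is injective and order-preserving.

Further, let $P_0$ be a subpolygon. For an edge $\varepsilon$ running from $x$ to $y$ in $\partial P_0$, write $I(\varepsilon)=I(f(x),f(y))$. These intervals are pairwise disjoint and contain no image of an ideal vertex of $P_0$. The ideal vertices of the faces lying beyond $\varepsilon$ map into $\bar I(\varepsilon)$.
\end{lemma}

\begin{proof}
It suffices to treat finite polygons, which we build one face at a time. Adding a bigon changes nothing. Adding a triangle along a boundary edge from $x$ to $y$ inserts a new ideal vertex between $x$ and $y$ in the boundary order. By hypothesis its image lies in $I(f(x),f(y))$, which by induction contains no earlier image. This proves the first assertion, and the others are then properties of the boundary order.
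\end{proof}

In particular, distinct triangles of a polygon share at most two ideal vertices.

\section{Taut patterns and their decompositions}\label{sec:patterns}

In this section and the next, a \emph{pair} $(N,V)$ consists of a compact, connected, oriented, irreducible $3$-manifold $N$ and a non-empty compact subsurface $V\subset\partial N$ with $\pi_1$-injective components. Then $\pi_1(N)$ is torsion-free. We call the elements of $X=X(N,V)$ \emph{cusps}. An arc with endpoints in $V$ is \emph{essential} if its lifts join distinct cusps. A \emph{$V$-disc} is a properly embedded disc with boundary in $V$. Together with a disc in $V$, it bounds a ball.

\subsection{Patterns and area}

\begin{definition}
A \emph{pattern} on $(N,V)$ is a subdivision of the closure of $\partial N\setminus V$ into bigons and triangles, with corners in $\partial V$ and with all edges essential, together with a sign for each face. The union of the faces of sign $\pm$ is denoted $R_\pm$. We orient $R_+$ as $\partial N$ and $R_-$ oppositely. If $V=\partial N$, the pattern is empty.
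\end{definition}

Fix a pattern, and let $\Gamma\subset\partial N$ be the union of $V$ and thin bands about the edges. Each oriented face defines a class in $H_2(N,\Gamma)$. Since $\partial N$ bounds, $[R_+]=[R_-]$, and we call this class $\rho$.

A compact, oriented, properly embedded surface $\Sigma\subset N$ is \emph{admissible} if $\partial\Sigma\subset\Gamma$, if $\partial\Sigma$ meets the bands in arcs parallel to the edges, and if no component of $\Sigma$ is a sphere or a $V$-disc. These arcs are the \emph{edges} of $\Sigma$, and the components of $\partial\Sigma\cap V$ are its \emph{ideal vertices}. Its \emph{area} is
\[
a(\Sigma)=\#\{\text{edges of }\Sigma\}-2\chi(\Sigma).
\]
Since edges are essential, no component is a disc with exactly one edge. Hence every component has non-negative area. Area is unchanged by cutting along an arc between ideal vertices, if we count both copies of the arc as edges. A bigon has area $0$ and a triangle has area $1$, so we write $a(R_\pm)$ for the number of triangles in $R_\pm$.

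Every $z\in H_2(N,\Gamma)$ is represented by an admissible surface, and we let $\|z\|$ be the least area of one. An admissible surface is \emph{essential} if each component of its preimage in $\wt N$ is simply connected and meets each cusp in at most one ideal vertex. The next lemma adapts arguments of Thurston \cite{Thu}.

\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item An admissible surface which has least area in its class and has no null-homologous component is essential.
\item $\|y+z\|\le\|y\|+\|z\|$ for all $y,z\in H_2(N,\Gamma)$.
\item $\|n\rho\|\ge n\|\rho\|$ for all $n\geq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A compression lowers area by $4$. A boundary compression along a disc meeting $\partial N$ in an arc of $V$ lowers it by $2$. Neither changes the class. To restore admissibility we discard spheres and $V$-discs, which are null-homologous and have areas $-4$ and $-2$. This cancels the saving only if everything arising from the compressed component is discarded, in which case that component was null-homologous. So our surface $\Sigma$ admits neither kind of compression.

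An innermost circle and outermost arc argument now shows that the double of $\Sigma$ is incompressible in the double of $N$ along $V$. By the loop theorem it is $\pi_1$-injective. Applying this to loops in $\Sigma$, and to doubles of arcs between ideal vertices, shows that $\Sigma$ is essential.

(2) Represent $y$ and $z$ as in (1), with disjoint edges, and isotope the two surfaces to meet transversely in as few components as possible. As both are essential and $N$ is irreducible, no circle of intersection bounds a disc in either surface, and every arc of intersection is essential. Hence their oriented cut-and-paste sum contains no sphere or $V$-disc. It is admissible and has area $\|y\|+\|z\|$.

(3) We may assume that $\rho\neq0$. Let $\Sigma$ represent $n\rho$. By duality there is a locally constant function $u\colon N\setminus\Sigma\to\mathbb Z$ which increases by $1$ across $\Sigma$, equals $0$ on $R_-\setminus\Gamma$, and equals $n$ on $R_+\setminus\Gamma$. For $1\le j\le n$, the frontier of $\{u\ge j\}$ is a union of components of $\Sigma$ representing $\rho$. These $n$ surfaces are disjoint, so $a(\Sigma)\ge n\|\rho\|$.
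\end{proof}

Summing over faces, part (2) gives $\|\rho\|\le a(R_\pm)$.

\begin{definition}
A pattern is \emph{taut} if $a(R_+)=a(R_-)=\|\rho\|$.
\end{definition}

For instance, a pattern without triangles is taut.

\subsection{Decompositions}\label{subsec:cut}

Let $\Sigma$ be an essential admissible surface with no closed components, whose edges are disjoint from those of the pattern. Let $N'$ be the result of cutting $N$ along $\Sigma$, and let $V'=V\cap N'$. Each component of $(N',V')$ is a pair, and we give it a pattern as follows.

The edges of $\Sigma$ cut the old faces into bigons and triangles, which keep their signs. Subdivide $\Sigma$ into bigons and triangles by essential arcs. There are $a(\Sigma)$ triangles, and the arcs can be chosen to miss any given family of disjoint essential arcs in $\Sigma$. Of the two copies of $\Sigma$ in $\partial N'$, let $\Sigma_+$ be the one on which the orientations of $\Sigma$ and $\partial N'$ agree, and let $\Sigma_-$ be the other. Give the faces of $\Sigma_\pm$ the sign $\pm$. All the new edges are essential in $N$, and so in $N'$. We use primes for the objects associated with the new pattern. Thus $a(R'_\pm)=a(R_\pm)+a(\Sigma)$.

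\begin{lemma}\label{lem:taut}
Suppose that the pattern on $N$ is taut and that
\begin{equation}\label{eq:taut}
\|[\Sigma]+\rho\|\ge a(\Sigma)+\|\rho\|.
\end{equation}
Then the pattern on each component of $N'$ is taut.
\end{lemma}

\begin{proof}
Let $F\subset N'$ be an admissible surface representing $\rho'$. If two adjacent edges of $F$ in a band have opposite orientations, join them by a strip and push the strip off the boundary. This preserves the class and the area. The component it produces has non-negative area, so $F$ remains admissible.

Call an edge of the pattern on $N'$ a \emph{suture} if it separates faces of opposite signs. After the operations above, $F$ has one edge along each suture and no other edges. Let $\Gamma''$ be the union of $V'$ and the bands about the sutures. Since $H_2(\Gamma',\Gamma'')=0$, the surfaces $F$ and $R'_+$ are homologous in $H_2(N',\Gamma'')$.

Every suture is an old edge or a copy of an edge of $\Sigma$, so we may take $\Gamma''\subset\Gamma$. Then $F$ is an admissible surface in $N$ representing $[\Sigma]+\rho$. By \eqref{eq:taut} and tautness,
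\[
a(F)\ge a(\Sigma)+\|\rho\|=a(R_+')=a(R_-').
\]
On each component of $N'$ we have $\|\rho'\|\le a(R'_\pm)$, so equality holds on each component.
\end{proof}

\begin{lemma}\label{lem:exists}
Every class in $H_2(N,\partial N)$ is represented by an essential admissible surface $\Sigma$ which satisfies \eqref{eq:taut} and has no component that is null-homologous in $H_2(N,\Gamma)$.
\end{lemma}

\begin{proof}
Since $\partial N$ is obtained from $\Gamma$ by attaching discs, the class lifts to some $z\in H_2(N,\Gamma)$. As $\rho$ maps to zero in $H_2(N,\partial N)$, each $z+n\rho$ is also a lift. By Lemma \ref{lem:norm}, the integers $\|z+n\rho\|-n\|\rho\|$, for $n\ge0$, are bounded below by $-\|z\|$. Choose $n$ attaining their minimum, so that
\[
\|z+(n+1)\rho\|\ge\|z+n\rho\|+\|\rho\|.
\]
Now represent $z+n\rho$ as in Lemma \ref{lem:norm}(1).
\end{proof}

\section{Construction of the circular orders}\label{sec:construction}

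Fix a pair $(N,V)$ with a pattern. A circular order on $X$ is \emph{compatible} with the pattern if the three cusps of every lifted triangle, listed according to its orientation in $R_\pm$, form a positive triple.

To glue such orders we need some control over roots. A \emph{positive sheet} is a component of the preimage in $\wt N$ of the union of $R_+$ and all the bigons, oriented as $\partial\wt N$. \emph{Negative sheets} are defined in the same way from $R_-$, with the opposite orientation.

\begin{definition}
A $\pi_1(N)$-invariant circular order on $X$ is \emph{good} if it is compatible with the pattern and has the following property. Whenever $g\in\pi_1(N)$ preserves a cut of $X$ and some power $g^k\ne1$ preserves a sheet, $g$ also preserves that sheet.
\end{definition}

\begin{lemma}\label{lem:sheet}
If $X$ has a compatible circular order, then every sheet with non-trivial stabiliser is a polygon.
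\end{lemma}

\begin{proof}
We must show that such a sheet $Q$ is simply connected. Suppose that $Q$ contains a triangle. By Lemma \ref{lem:polygon}, the ideal vertices of the universal cover of $Q$ inject into $X$. A deck transformation of this cover therefore fixes every ideal vertex, hence every triangle, and so is trivial. Otherwise $Q$ is a linear or circular chain of bigons. A circular chain is compact, so has trivial stabiliser.
\end{proof}

The stabiliser of such a sheet acts freely on its dual tree. Each of its non-trivial elements thus has an \emph{axis}, which is a bi-infinite chain of faces, and an element has the same axis as its non-trivial powers.

\subsection{Balls}

We use the following form of the max-flow min-cut theorem \cite{Gale}. Let $d$ be a real function with sum zero on the vertices of a finite graph, and let $\lambda\geq 0$. Suppose that $|\sum_{Z}d|\le\lambda\, b(Z)$ for every set $Z$ of vertices, where $b(Z)$ is the number of edges leaving $Z$. Then there is a flow with divergence $d$ whose absolute value on each edge is at most $\lambda$.

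\begin{proposition}\label{prop:ball}
If $N$ is a ball and the pattern is taut, then $X$ has a good order.
\end{proposition}

\begin{proof}
Only compatibility is at issue. We may assume that $V\neq\partial N$, so that $V$ is a union of discs and the graph dual to the pattern is connected.

For a set $Z$ of faces, let $p(Z)$ and $n(Z)$ be its numbers of positive and negative triangles, and let $b(Z)$ be the number of edges with exactly one side in $Z$. Let $[Z]\in H_2(N,\Gamma)$ be the class of the union of these faces, oriented as $\partial N$. Suppose that $b(Z)>0$. The boundary circles of this union which contain edges span disjoint discs in $N$. These discs represent $[Z]$, so $\|[Z]\|\le b(Z)-2$. Since $\rho=[R_+\setminus Z]+[R_-\cap Z]+[Z]$, tautness and Lemma \ref{lem:norm}(2) give
\[
a(R_+)\le a(R_+)-p(Z)+n(Z)+b(Z)-2.
\]
Applying this to the complement of $Z$ as well, and using $a(R_+)=a(R_-)$, we obtain
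\[
|p(Z)-n(Z)|\le b(Z)-2.
\]

Let $d$ be $-\frac12$ on positive triangles, $\frac12$ on negative triangles and $0$ on bigons. We have shown that $d$ satisfies the hypothesis of the flow theorem on the dual graph for some $\lambda<\frac12$. So there is an antisymmetric function $u$ on directed edges, with $|u|<\frac12$, whose sum around each face $\varphi$, oriented as $\partial N$, is $d(\varphi)$. The function $u+\frac12$ takes values in $(0,1)$. Its sum is $1$ around bigons and positive triangles, and $2$ around negative triangles.

Modulo $1$, then, $u+\frac12$ is a cocycle on the sphere obtained from $\partial N$ by collapsing each component of $V$ to a point. It is the coboundary of some $t\colon X\to\mathbb R/\mathbb Z$. The sums just computed say that $t$ takes every triangle, oriented as in $R_\pm$, to a positive triple. Perturb $t$ to be injective and pull back the order of $\mathbb R/\mathbb Z$.
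\end{proof}

\subsection{Gluing}

\begin{proposition}\label{prop:glue}
Let $N'$ be obtained by cutting $N$ along $\Sigma$ as in \S\ref{subsec:cut}. If every component of $N'$ is a handlebody whose set of cusps has a good order, then $X(N,V)$ has a good order.
\end{proposition}

\begin{proof}
Let $G=\pi_1(N)$, and let $T$ be the tree dual to the preimage of $\Sigma$ in $\wt N$. Its edges $e$ correspond to polygons $\wt\Sigma_e$, and its vertices $v$ to universal covers $\wt N_v$ of components of $N'$. For $x\in X$, let $T_x$ be the subtree spanned by the $v$ for which $\wt N_v$ meets $x$.

As $\Sigma$ is essential, $x$ meets each $\wt\Sigma_e$ in a connected set, and hence meets each $\wt N_v$ in a connected set. So, in the notation of Proposition \ref{prop:amalgam}, $X_v$ is the set of cusps of $\wt N_v$, and $X_e$ is the non-empty set of ideal vertices of $\wt\Sigma_e$. Give the sets $X_v$ their good orders. By Lemma \ref{lem:polygon}, the orders on both sides of $e$ restrict to the boundary order on $X_e$.

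\begin{claim}\label{claim:root}
If $g\in G_v$ preserves a cut of $X_v$ and some power $g^k\neq1$ fixes an edge $e$ at $v$, then $g$ fixes $e$.
\end{claim}

\begin{proof}
The copy of $\wt\Sigma_e$ in $\partial\wt N_v$ lies in a sheet. This sheet is preserved by $g^k$, and hence by $g$. The axis of $g^k$ lies in $\wt\Sigma_e$ and is also the axis of $g$. So $g\wt\Sigma_e$ and $\wt\Sigma_e$ share a face.
\end{proof}

\begin{claim}\label{claim:star}
Condition $(*)$ of Proposition \ref{prop:amalgam} holds.
\end{claim}

\begin{proof}
Let $H\le G_v$ preserve a cut of $X_v$, and let $e$ be an edge at $v$. It suffices to find an $H$-invariant linear order on $H/K$, where $K=H\cap G_e$, since distinct orbits of edges may be ordered arbitrarily.

We first show that $K$ is cyclic. In the oriented boundary of each face of $\wt\Sigma_e$, exactly one edge is decreasing for the cut. An interior edge is decreasing for exactly one of its two faces. Hence the paths which leave each face through its decreasing edge all lead to the same boundary edge of $\wt\Sigma_e$, or all lead to the same end of its dual tree. The group $K$ fixes this edge or end and acts freely on the dual tree, so it is trivial or infinite cyclic.

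The group $H$ is free. If $K$ is trivial, we use a left-order on $H$. Otherwise $K=\langle\kappa\rangle$ contains all roots of $\kappa$ in $H$, by Claim \ref{claim:root}, and so is the centraliser of $\kappa$. The map $hK\mapsto h\kappa h^{-1}$ identifies $H/K$ with a conjugacy class, on which a bi-order of $H$ induces the required order. (Compare \cite{ADS}.)
\end{proof}

Proposition \ref{prop:amalgam} now gives a $G$-invariant circular order on $X$. It is compatible with the pattern, because every triangle of $N$ contains a triangle of $N'$ with the same cusps and sign.

It remains to check the condition on roots. Suppose that $g$ preserves a cut of $X$ and that $h=g^k\ne1$ preserves a sheet $Q$. We may assume that $k\geq2$. We take $Q$ to be positive; for a negative sheet, exchange $\Sigma_+$ and $\Sigma_-$ in what follows. Subdivide $Q$ along the lifted edges of $\Sigma$, and let $C$ be the axis of $h$ in $Q$. We must show that $gQ=Q$.

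Suppose that a chain of faces in a positive sheet crosses $\wt\Sigma_e$ along a boundary edge $\varepsilon$ of $\wt\Sigma_e$, passing to the side on which the copy of $\wt\Sigma_e$ belongs to $\Sigma_+$. Call this a \emph{positive crossing}. On that side, the chain and $\wt\Sigma_e$ are both oriented as the boundary. So attaching the rest of the chain to $\wt\Sigma_e$ along $\varepsilon$ produces a polygon to which Lemma \ref{lem:polygon} applies, and we obtain:
\begin{itemize}
\item[$(\dagger)$] after a positive crossing at $\varepsilon$, all cusps of the chain lie in $\bar I(\varepsilon)$.
\end{itemize}
We consider three cases.

\smallskip
\noindent\emph{Case 1: $C$ consists of bigons.} Then $C$ is a strip. Since $h$ preserves orientation, it preserves each boundary line of the strip. One such line $L$ is a boundary component of a cusp $x$, so $hx=x$. As $g$ preserves a linear order on $X$, also $gx=x$. Now $x$ is the universal cover of a compact orientable surface, and the peripheral subgroups of such a surface are closed under taking roots. Hence $gL=L$, and so $gC=C$.

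\smallskip
\noindent\emph{Case 2: $C$ contains a triangle and $g$ fixes no vertex of $T$.} Let $e$ be an edge on the axis of $g$ in $T$. Replacing $g$ by $g^{-1}$ if necessary, assume that the attracting end of this axis lies on the $\Sigma_+$ side of $e$. The chains $C$ and $gC$ are both translated by $h$. Traversed in the direction of translation, they therefore make positive crossings of $\wt\Sigma_e$, say at $\varepsilon_0$ and $\varepsilon_1$. If $gQ\neq Q$, then $\varepsilon_0\ne\varepsilon_1$, so $I(\varepsilon_0)$ and $I(\varepsilon_1)$ are disjoint.

Since $h$ moves each triangle of $Q$, it moves some cusp $y$ of $C$. The sequence $(g^my)$ is then strictly monotone for the cut preserved by $g$. By $(\dagger)$, for large $n$ its terms
\[
h^ny,\quad gh^ny,\quad h^{n+1}y,\quad gh^{n+1}y
\]
lie alternately in $I(\varepsilon_0)$ and $I(\varepsilon_1)$. Four circularly ordered points cannot alternate between two disjoint intervals. Thus $gQ=Q$.

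\smallskip
\noindent\emph{Case 3: $g$ fixes a vertex of $T$.} The vertices $v$ for which $\wt N_v$ meets $C$ span an $h$-invariant subtree $T_C$. Choose a vertex $v$ fixed by $g$ and as close as possible to $T_C$. If $v\notin T_C$, then $h$ fixes the first edge of the geodesic from $v$ to $T_C$. By Claim \ref{claim:root} so does $g$, contrary to the choice of $v$. So $C$ meets $\wt N_v$, and being $h$-invariant, it does so infinitely often in both directions.

Each excursion of $C$ from $\wt N_v$ leaves and returns through distinct boundary edges $\varepsilon,\varepsilon'$ of a single $\wt\Sigma_e$. Replace the excursion by the chain of faces joining $\varepsilon$ to $\varepsilon'$ in the copy of $\wt\Sigma_e$ in $\partial\wt N_v$. If this copy belongs to $\Sigma_-$, then the excursion begins with a positive crossing. In that case $(\dagger)$ places the ends of $\varepsilon'$ in $\bar I(\varepsilon)$, so $\varepsilon$ and $\varepsilon'$ have the same ends, and the chain joining them consists of bigons.

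These replacements therefore produce an $h$-invariant chain $C'$ in $\partial\wt N_v$ which does not backtrack and has no negative triangles. It lies in a positive sheet of $\wt N_v$, where it is the axis of $h$. Since the order on $X_v$ is good, $g$ preserves this sheet, and hence preserves $C'$. So $g$ permutes the faces of $C'$ which do not come from $\Sigma$. These are the faces of $C$ in $\wt N_v$. Thus $gQ$ meets $Q$, and $gQ=Q$.
\end{proof}

\subsection{Handlebodies}

\begin{proposition}\label{prop:handlebody}
If $N$ is a handlebody and the pattern is taut, then $X(N,V)$ has a good order.
\end{proposition}

\begin{proof}
A \emph{disc system} is an admissible union $\D$ of discs which cuts $N$ into balls. One exists, because the boundaries of a complete set of meridian discs can be isotoped into $\Gamma$, and no meridian disc is a $V$-disc. Let $\mathcal G(\D)$ be the graph with a vertex for each of these balls and an edge for each disc of positive area. The \emph{complexity} of $\D$ is the triple
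\[
\Big(\sum_{D\in\D}a(D)^2,\ \ b_1(\mathcal G(\D)),\ \ \#\{\text{bigons in }\D\}\Big),
\]
ordered lexicographically. Each entry is additive over the components of a disconnected manifold.

We induct on the least complexity of a disc system. Proposition \ref{prop:ball} deals with balls, so assume that $N$ is not a ball, and let $\D$ have least complexity. By Proposition \ref{prop:glue}, it is enough to cut $N$ so that every component of $N'$ is taut and has a disc system of smaller complexity.

Suppose first that $\D$ contains a bigon $D$. Then $D$ is essential and $\|[D]\|=0$, so $\|[D]+\rho\|\ge\|\rho\|$ by Lemma \ref{lem:norm}(2). By Lemma \ref{lem:taut}, cutting along $D$ preserves tautness. The remaining discs form a disc system with fewer bigons, and the first two entries of the complexity do not increase.

Now suppose that $\D$ contains no bigon. Apply Lemma \ref{lem:exists} to a non-zero class in $H_2(N,\partial N)$. The resulting surface $\Sigma$ has no closed components, as $N$ is a handlebody. Isotope $\Sigma$ and $\D$ so that their edges are disjoint and they meet transversely in as few components as possible. There are then no circles of intersection.

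We claim that every arc of intersection is essential. Otherwise, since $\Sigma$ is essential, an outermost inessential arc $\delta\subset D\in\D$ cuts off a disc $\Delta\subset\Sigma$ with $\partial\Delta\subset\delta\cup V$ and with interior disjoint from $\D$. If $\delta$ also cuts off a disc containing no edge from $D$, the two discs form a $V$-disc, and an isotopy of $D$ reduces the intersection. If not, surgery on $D$ along $\Delta$ yields admissible discs $D_1,D_2$ with $a(D_1)+a(D_2)=a(D)-2$. Replacing $D$ by $D_1\cup D_2$ gives a disc system of smaller complexity. Either outcome is a contradiction, which proves the claim.

Cut $N$ along $\Sigma$, using a subdivision of $\Sigma$ which misses the arcs $\Sigma\cap\D$. The components of $N'$ are taut by Lemma \ref{lem:taut}. Let $\D'$ be the set of pieces into which $\Sigma$ cuts $\D$. Their edges are essential arcs in faces of $N'$, so $\D'$ is admissible after an isotopy. The surface $\Sigma$ meets each ball complementary to $\D$ in an incompressible surface, that is, in discs. Hence $\D'$ cuts $N'$ into balls.

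The pieces of each $D\in\D$ have non-negative areas with sum $a(D)$. So the first entry of the complexity decreases, unless every $D$ has exactly one piece of positive area. In that event the first entry is unchanged, and the natural map $\mathcal G(\D')\to\mathcal G(\D)$ is bijective on edges, hence injective on $H_1$. As $\D$ has no bigons, $H_1(\mathcal G(\D))=H_1(N)$. Classes in the image are represented by loops in $N'$, so they are killed by the non-zero homomorphism $H_1(N)\to\mathbb Z$ dual to $\Sigma$. Therefore $b_1(\mathcal G(\D'))<b_1(\mathcal G(\D))$, and the induction is complete.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first derive Theorem \ref{thm:haken}, Corollary \ref{cor:main} and Theorem \ref{thm:lam} from Theorem \ref{thm:cusps}.

\begin{proof}[Proof of Theorem \ref{thm:haken}]
Let $S$ be a closed, connected, two-sided, incompressible surface of positive genus in the Haken manifold $W$, and let $T$ be the tree dual to its preimage in $\wt W$. The edges at a vertex of $T$ correspond to $X(M,\partial M)$ for a component $M$ of $W$ cut along $S$. By Theorem \ref{thm:cusps} they can be circularly ordered, equivariantly. Lemma \ref{lem:planar} then gives an invariant circular order on the directed edges of $T$. Their stabilisers are conjugates of $\pi_1(S)$, which is $LO$. So $W$ is $CO$ by Lemma \ref{lem:free}.
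\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) follows from Theorem \ref{thm:haken} and \cite[Theorem 1.1]{BaCl}. Part (2) follows from (1), since an integer homology sphere has no non-trivial cyclic cover. For (3), $W$ is non-Haken by Theorem \ref{thm:haken} and is not Seifert fibred by \cite[Theorem 1.2]{BaCl}. By geometrisation it is hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lam}]
Let $\Lambda\subset W$ be the lamination. We use the following standard facts; see \cite{GO} and \cite[\S 2]{CD}. The universal cover $\wt W$ is $\mathbb R^3$. The leaves of $\wt\Lambda$ are properly embedded planes, and each meets a small product chart in at most one plaque.

Thus each leaf bounds two closed \emph{half-spaces}. If $h$ is one of them, we write $h^*$ for the other. Two half-spaces with different boundaries are nested, are disjoint, or cover $\wt W$. The union of a strictly increasing sequence of half-spaces $k_n$ is open, and the components of its complement are half-spaces bounded by the limit leaves of the sequence $\partial k_n$.

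To each half-space $h$ we associate an open set $U$, which we call a \emph{node}.
\begin{enumerate}
\item[(a)] If $\partial h$ is not a limit of leaves outside $h$, then $U$ is the complementary region of $\wt\Lambda$ adjacent to $h$.
\item[(b)] Otherwise, take leaves outside $h$ converging monotonically to $\partial h$ along a transversal. Let $k_n$ be the half-spaces which they bound and which miss $h$, and put $U=\bigcup k_n$.
\end{enumerate}
The components of $\wt W\setminus U$ are the \emph{outer} half-spaces of the node. Any one of them determines the node, and in type (b) it determines the sequence $(k_n)$ up to cofinality.

Each outer half-space $h'$ defines a \emph{direction} at $U$, and a half-space \emph{lies in} this direction if it is contained in $h'$. In type (b) there is one further direction, the \emph{inner} one, and a half-space lies in it if it is contained in some $k_n$. Three properties follow at once from the definitions. Half-spaces lying in different directions at $U$ are disjoint. A half-space which properly contains an outer half-space lies in no direction at $U$. For every half-space $h$, exactly one of $h,h^*$ lies in a direction at $U$.

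We circularly order the directions at each node, equivariantly. In type (a), the closure of $U$ is simply connected and irreducible and is bounded by planes, so we apply Theorem \ref{thm:cusps} to its quotient by its stabiliser. In type (b), either there are only two directions, or the boundary leaves of $U$ form a cataclysm. In the latter case we take an invariant linear order on these leaves and put the inner direction first.

\begin{claim}\label{claim:nodes}
Let $U\neq U'$ be nodes. There is a direction $d$ at $U$ such that all half-spaces lying in the other directions at $U$ lie in a single direction at $U'$.
\end{claim}

\begin{proof}
It suffices to find $h$ lying in a direction $d$ at $U$ such that $h^*$ lies in a direction at $U'$. Indeed, half-spaces in the other directions at $U$ then miss $h$, so are contained in $h^*$.

Let $h_0$ be an outer half-space of $U$. If $h_0^*$ lies in a direction at $U'$, take $h=h_0$. Otherwise $h_0$ lies in a direction at $U'$, and it is not outer for $U'$ because $U'\neq U$. So it is properly contained in a half-space $k$ lying in a direction at $U'$. Then $k$ lies in no direction at $U$, and we take $h=k^*$.
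\end{proof}

\begin{claim}\label{claim:median}
Any three pairwise disjoint half-spaces $h_1,h_2,h_3$ lie in three different directions at exactly one node.
\end{claim}

\begin{proof}
Uniqueness follows from Claim \ref{claim:nodes}. For existence, let $\mathcal S$ be the set of half-spaces which contain $h_1$ and miss $h_2\cup h_3$. It is linearly ordered by inclusion. If it has a largest element $k$, let $U$ be the node associated to $k$, and let $d$ be the direction defined by $k$. If not, its union is a node $U$ of type (b), and we let $d$ be the inner direction.

In either case all members of $\mathcal S$ lie in $d$, while $h_2$ and $h_3$ lie in directions other than $d$. If these two directions were the same, then $h_2\cup h_3$ would lie in the interior of a half-space $k'$ missing every member of $\mathcal S$. But then $(k')^*$ would belong to $\mathcal S$ and would properly contain every member of $\mathcal S$, which is absurd.
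\end{proof}

Call this node the \emph{median} of the triple, and let $c(h_1,h_2,h_3)=\pm1$ be the circular order of the three directions. Then $c$ is invariant and alternating. It does not change when a half-space of the triple is replaced by a smaller one.

We check the cocycle identity for pairwise disjoint $h_1,\dots,h_4$. Each $h_i$ lies in a direction at the median of the other three, since $h_i^*$ contains these three and so cannot. Let $U$ be the median of $h_1,h_2,h_3$. If $h_4$ lies in a fourth direction at $U$, then all four triples have median $U$ and the identity holds. Otherwise we may assume that $h_3$ and $h_4$ lie in the same direction at $U$, so that $c(h_1,h_2,h_3)=c(h_1,h_2,h_4)$. They lie in different directions at the median $U'$ of $h_1,h_3,h_4$, so their direction at $U$ is the exceptional one in Claim \ref{claim:nodes}. Hence $h_1$ and $h_2$ lie in the same direction at $U'$. Thus $c(h_1,h_3,h_4)=c(h_2,h_3,h_4)$, and the identity holds again.

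A finite set of leaves has a dual tree, whose directed edges are the half-spaces they bound. The edges leaving a vertex correspond to pairwise disjoint half-spaces, so $c$ orders them circularly. We thus obtain a contour order. Omitting a leaf contracts an edge of the tree. Since $c$ is unchanged by shrinking half-spaces, the circular order at the merged vertex is the one induced by contraction in the plane. So these contour orders are compatible, and they define an invariant circular order on the set of all half-spaces.

The stabiliser of a half-space is the fundamental group of an orientable surface. Lemma \ref{lem:free} now shows that $W$ is $CO$.
\end{proof}

It remains to prove Theorem \ref{thm:cusps}.

\begin{proof}[Proof of Theorem \ref{thm:cusps}]
We may assume that $V\neq\emptyset$. Call a pair $(N,V)$ \emph{orderable} if $X(N,V)$ has an invariant circular order. We show that all pairs are orderable, in three steps, and then treat non-compact manifolds. Closed incompressible surfaces are understood to be connected, two-sided and of positive genus.

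\begin{claim}\label{claim:small}
Suppose that $(N,V)$ has a pattern without triangles, and that every closed incompressible surface in $N$ is parallel to a component of $V$. Then $(N,V)$ is orderable.
\end{claim}

\begin{proof}
The pattern is taut, so by Proposition \ref{prop:handlebody} we may assume that $N$ is not a handlebody. For each closed component $S$ of $V$, the map $H^1(N;\mathbb Q)\to H^1(S;\mathbb Q)$ is non-zero, since the kernel of $H_1(\partial N;\mathbb Q)\to H_1(N;\mathbb Q)$ is isotropic. We can therefore choose a class $\zeta\in H^1(N)$ which restricts non-trivially to every such $S$. Represent its dual by a surface $\Sigma$ as in Lemma \ref{lem:exists}. A closed component of $\Sigma$ would be parallel to a component of $V$, and so null-homologous in $H_2(N,\Gamma)$. Hence there is none.

A closed incompressible surface in $N'$ would be incompressible in $N$, and $\zeta$ would vanish on it. This is impossible, as it would be parallel to a component of $V$. So the components of $N'$ are handlebodies. They are taut by Lemma \ref{lem:taut}, and the claim follows from Propositions \ref{prop:handlebody} and \ref{prop:glue}.
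\end{proof}

The next two steps use the following consequence of Lemma \ref{lem:planar}. Cut $N$ along a family of disjoint closed incompressible surfaces or discs which miss $V$. For each piece $N_i$, let $V_i$ be the union of $V\cap N_i$ and the copies of these surfaces in $\partial N_i$. \emph{If every $(N_i,V_i)$ is orderable, then so is $(N,V)$.} To see this, take the tree dual to the lifted surfaces, and for each cusp of $(N,V)$ attach a pendant edge to the vertex whose piece contains that cusp. The edges at each original vertex then correspond to some $X(N_i,V_i)$, and $X(N,V)$ embeds equivariantly in the set of directed edges.

\begin{claim}\label{claim:bigons}
Every pair which has a pattern without triangles is orderable.
\end{claim}

\begin{proof}
By Kneser--Haken finiteness, the interior of $N$ contains a maximal family of disjoint, pairwise non-parallel, closed incompressible surfaces, where boundary-parallel surfaces are allowed. Cut along this family. Each $(N_i,V_i)$ inherits a pattern without triangles, and by maximality it satisfies the hypothesis of Claim \ref{claim:small}.
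\end{proof}

\begin{claim}\label{claim:compact}
Every pair is orderable.
\end{claim}

\begin{proof}
Let $Z$ be the complement in $\partial N$ of an open regular neighbourhood of $V$. Cut $N$ along disjoint discs with boundary in $Z$ until, in each piece $N_i$, the compressed surface $Z_i$ is $\pi_1$-injective. The complement of $(V\cap N_i)\sqcup Z_i$ in $\partial N_i$ consists of annuli. A spanning arc of such an annulus joins $V$ to $Z_i$, so it is essential, and it cuts the annulus into a bigon. By Claim \ref{claim:bigons}, the pair $(N_i,(V\cap N_i)\sqcup Z_i)$ is orderable.

The stabilisers of its cusps are fundamental groups of orientable surfaces, and $\pi_1(N_i)$ acts freely on the lifts of the cutting discs. By Lemma \ref{lem:free} we can add these lifts to the circular order. Discarding the cusps which come from $Z_i$ shows that $(N_i,V_i)$ is orderable. Hence so is $(N,V)$.
\end{proof}

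Finally, let $(Y,V)$ be as in the theorem, and put $X=X(Y,V)$. The circular orders on $X$ form a compact subset of $\{0,\pm1\}^{X^3}$, and invariance is a family of closed conditions, each involving finitely many points. It is therefore enough to prove the following. Given finite sets $A\subset X$ and $F\subset\pi_1(Y)$, there is a circular order $c$ on $A$ such that $c(g\tau)=c(\tau)$ whenever $g\in F$ and $\tau,g\tau\in A^3$.

Represent the elements of $F$ by based loops, and those of $A$ by paths from the base point to $V$. Each of the finitely many equations $gx=x'$, with $g\in F$ and $x,x'\in A$, is witnessed by a path in $V$ and a homotopy in $Y$. All of these lie in a compact connected submanifold $N\subset Y$, with the paths in $V$ and the endpoints lying in a compact subsurface $V_0\subset V\cap\partial N$. After filling in discs and balls, we may assume that $(N,V_0)$ is a pair.

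Then $F$ lifts to $\pi_1(N)$ and $A$ lifts injectively to $X(N,V_0)$, in such a way that the equations $gx=x'$ still hold. Restricting the order given by Claim \ref{claim:compact} to the lift of $A$ yields the required order $c$. This completes the proof.
\end{proof}

\end{document}
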